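\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks=false]{hyperref}
\usepackage[nameinlink]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\ii{\mathrm{i}}
\def\defeq{\mathrel{\mathop:}=}
\def\norm#1{{\left\|#1\right\|}}
\def\ket#1{{|#1\rangle}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\polylog}{polylog}

\title[Lattice Hamiltonians in Optimal Depth]{Simulating Lattice Hamiltonians\\in Optimal Circuit Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct quantum circuits that simulate any finite-range Hamiltonian on a lattice of $n$ qubits, for time $T$ and to error $\eps$, in depth $O(T+\log\log(n/\eps))$. The circuits use two-qubit gates with arbitrary connectivity, their size is $nT$ up to polylogarithmic factors, and the doubly logarithmic term is optimal. If the gates must respect the lattice and each site holds polylogarithmically many ancillas, we obtain the depth $O(T+\ell/\log(2+\ell/T))$ with $\ell=\log(n/\eps)$. We prove a matching lower bound, valid until this quantity reaches the side of the lattice. The construction moves the corrections to a product formula onto auxiliary qubits, and repairs the rare failures of this procedure without stopping the rest of the lattice.
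\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lattice Hamiltonians and Circuit Depth}
Consider $n=L^{d}$ qubits at the sites of $\{0,\dots,L-1\}^{d}$, with distances measured in the maximum norm, and a Hamiltonian
\begin{equation}
  \label{eq:H}
  H(t)=\sum_{e}c_{e}(t)P_{e},
  \qquad
  -1\le c_{e}(t)\le 1.
\end{equation}
Here $P_{e}$ runs over the \textit{elementary strings}, i.e., the Pauli strings other than the identity whose support has diameter at most $\xi\ge1$. The coefficients are constant on each interval $[i,i+1)$ with $i\in\Z$. We write $U(T)$ for the evolution from time $0$ to time $T$. We take $T$ to be a positive integer, since a shorter last interval can be absorbed into the coefficients. All constants depend only on $d$ and $\xi$, and logarithms have base $2$.

A \textit{circuit} is a sequence of layers of disjoint, otherwise arbitrary, one- and two-qubit gates. Its \textit{depth} is the number of layers, and its \textit{size} is the number of gates plus the number of qubits. A circuit $W$ \textit{simulates} a unitary $U$ to error $\eps$ if there is a unit vector $g$ of the ancillas such that
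\begin{equation*}
  \norm{W(\psi\otimes\ket{0})-U\psi\otimes g}\le\eps
  \quad\text{for every unit vector }\psi.
\end{equation*}
In a \textit{lattice circuit}, each ancilla is also assigned to a site, and each gate acts within one site or on two nearest neighbors. We assume $0<\eps\le1/4$, and set
\begin{equation*}
  \ell\defeq\log(n/\eps),
  \qquad
  \ell_{T}\defeq\log(nT/\eps).
\end{equation*}

The system itself produces $U(T)$ in time $T$, whatever the values of $n$ and $\eps$. It is natural to ask how close a circuit can come to this. The question of the minimum depth is raised explicitly by \citet{SWYYZ}.

\subsection{Block Decomposition Approach}
A product formula of fixed order $p$ has depth $O(T(nT/\eps)^{1/p})$ on a lattice~\cite{CS}. \citet{HHKL} used the Lieb--Robinson bound to split the evolution into blocks of side $O(\ell_{T})$, and obtained the depth $T\ell_{T}^{O(1)}$. \citet{SWYYZ} lowered this to $O(T\ell_{T})$, and \citet{MDK} came within a factor $\ell_{T}\log^{2}\ell_{T}$ of that bound without ancillas. A bound $O(T\ell_{T}^{\delta}+\ell_{T}\log\ell_{T})$, for every fixed $\delta>0$, is announced in \cite[Section~10.19.7]{Senge}.

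With arbitrary connectivity, \citet{ZWY} showed that the depth can be polynomial in $\log\log(1/\eps)$, and proved a lower bound $\Omega(\log\log(1/\eps))$ for sparse Hamiltonians. The exponent of $\log\log(1/\eps)$ in their upper bound is $3$, and it was lowered to $2$ by \citet{ZLY}.

\subsection{Issues of Existing Methods}
All of these bounds multiply $T$ by an unbounded factor. The reason is that every time step ends with a correction, or a step of amplitude amplification, for which the whole system has to wait.

The dependence on $\eps$ is a separate issue, present even for $T=1$. The lattice algorithms have depth polynomial in $\log(1/\eps)$. On the other hand, the depth in \cite{ZWY} is at least proportional to the number of terms in $H$. Applying that algorithm to the blocks of \cite{HHKL} therefore brings back a power of $\log(1/\eps)$.

\subsection{Main Result and Outline}
Our main result (\Cref{thm:main}) is that $U(T)$ can be simulated to error $\eps$ by a circuit of size $nT\ell_{T}^{O(1)}$ and depth
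\begin{equation}
  \label{eq:main}
  O\bigl(T+\log\log(n/\eps)\bigr).
\end{equation}
As a consequence (\Cref{thm:lattice}), a lattice circuit with $\ell_{T}^{O(1)}$ qubits per site achieves the depth
\begin{equation}
  \label{eq:lattice}
  O\left(T+\frac{\ell}{\log(2+\ell/T)}\right).
\end{equation}
\Cref{thm:lower} shows that the second term of \eqref{eq:main} is optimal when $\ell\le L$, and that \eqref{eq:lattice} is optimal whenever it is at most $L$. In this range the depth of lattice circuits is thus determined up to a constant factor, jointly in $n$, $T$ and $\eps$.

The method consists of the following steps:
\begin{itemize}
\item We write a time step as a product of Pauli rotations, whose angles decay exponentially with their length, and a remainder (\Cref{sec:expansion}).
\item We extend the circuit by \textit{slots}, i.e., Pauli gates controlled by auxiliary qubits. A long rotation can then be performed by acting on the auxiliary qubits before and after a long stretch of time. It fails with a small probability, and only the neighborhood of a failure waits for the repair (\Cref{sec:extended}).
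\item We feed the Dyson series of the remainder into the same slots. Its terms have short descriptions that can be decoded in parallel (\Cref{sec:remainder}).
\item We combine the result with the block decomposition (\Cref{sec:depth}).
\end{itemize}

Several ingredients are known. The expansion is of the type introduced by Zassenhaus (see \cite{Magnus}) and \citet{Fer}. The probabilistic rotation is a variant of the gadget of \citet{CGMSY}. Linear combinations of unitaries and oblivious amplitude amplification are taken from \citet{BCCKS}; they are used to compensate the error of a product formula in \cite{ZSJZ}, and are parallelized in \cite{ZWY}. Optimistic execution with rollback is due to \citet{Jefferson}. Asynchronous execution with random delays was studied by \citet{BS}, and our multiscale estimate of the delays follows the pattern of \citet{Gacs}.

Let us also say what we do not prove. We use polylogarithmically many ancillas per site, whereas the lattice circuits of \cite{HHKL,SWYYZ} use a bounded number. We do not know if \eqref{eq:lattice} holds under that restriction. We do not prove that the term $T$ in \eqref{eq:main} is necessary; removing it would speed up every nearest-neighbor circuit. Finally, we do not estimate the classical cost of finding the gates.

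\section{Product Expansion of a Time Step}
\label{sec:expansion}
\subsection{Definition of the Expansion}
In this section $H$ is constant in time. A \textit{label} is a pair $j=(m_{j},P_{j})$, where $P_{j}\neq1$ is a Pauli string that equals, up to a phase, a product of $m_{j}$ elementary strings whose supports have a connected intersection graph. We call $m_{j}$ the \textit{degree} of $j$, and the lexicographically first site of $\supp P_{j}$ its \textit{anchor}.

The support of $P_{j}$ has diameter at most $\xi m_{j}$, and at most $bm_{j}$ sites with $b\defeq(\xi+1)^{d}$. A connected family of $m$ elementary strings can be traversed by a walk of at most $2m$ steps in a graph of bounded degree. Hence at most $C^{m}$ labels of degree $m$ contain a given site.

We say that $j$ is of \textit{stage} $k$ if $2^{k}\le m_{j}<2^{k+1}$. For stage $k$, divide the lattice into boxes of side $\xi2^{k+2}$, colored with $2^{d}$ colors by the parities of their positions, and assign each label to the box of its anchor. Labels in different boxes of the same color have disjoint supports. We fix a total order of the labels that sorts them first by stage and then by color.

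\begin{definition}[Product expansion]
  \label{def:expansion}
  Start with $K(s)\defeq H$, and go through the labels in increasing order. At the label $j$,
  \begin{enumerate}
  \item define $\theta_{j}$ so that $m_{j}\theta_{j}$ is the coefficient of $s^{m_{j}-1}P_{j}$ in $K(s)$;
  \item set $E_{j}(s)\defeq\exp(-\ii\theta_{j}s^{m_{j}}P_{j})$;
  \item replace $K$ by $E_{j}^{\dagger}\bigl(K-m_{j}\theta_{j}s^{m_{j}-1}P_{j}\bigr)E_{j}$.
  \end{enumerate}
  For a power of two $r$, let $V_{r}(s)$ be the product of the $E_{j}(s)$ with $m_{j}<r$, in increasing order from left to right. Let $K_{r}(s)$ be the value of $K(s)$ after these labels.
\end{definition}

Step 3 is the passage to the interaction picture with respect to $E_{j}$. Therefore,
\begin{equation}
  \label{eq:factorization}
  e^{-\ii sH}=V_{r}(s)R_{r}(s),
  \qquad
  \ii\dot{R}_{r}=K_{r}R_{r},
  \qquad
  R_{r}(0)=1.
\end{equation}

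We shall need an explicit form of $K_{r}$. A \textit{history} with \textit{root} $e$ is a sequence $h=(e;j_{1},\dots,j_{q})$ with $q\ge0$ and $j_{1}\le\dots\le j_{q}$. Let $\nu_{i}$ be the number of $i'\le i$ with $j_{i'}=j_{i}$. Define $m_{h}$, the Pauli string $P_{h}$ and the number $w_{h}$ by
\begin{equation*}
  m_{h}\defeq1+\sum_{i=1}^{q}m_{j_{i}},
  \qquad
  w_{h}P_{h}\defeq c_{e}\left(\prod_{i=1}^{q}\frac{2\ii\theta_{j_{i}}}{\nu_{i}}\right)P_{j_{q}}\cdots P_{j_{1}}P_{e},
\end{equation*}
and call $(m_{h},P_{h})$ the \textit{value} of $h$. We call $h$ \textit{admissible} if, for each $i$, the truncation $h'=(e;j_{1},\dots,j_{i-1})$ satisfies
\begin{equation}
  \label{eq:admissible}
  P_{j_{i}}P_{h'}=-P_{h'}P_{j_{i}}
  \qquad\text{and}\qquad
  j_{i}<(m_{h'},P_{h'}).
\end{equation}
Anticommuting strings overlap, and so the value of an admissible history is a label.

\begin{lemma}
  \label{lem:histories}
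  After the labels up to $j$ have been processed, $K(s)=\sum_{h}w_{h}s^{m_{h}-1}P_{h}$, where $h$ runs over the admissible histories that use only labels $\le j$ and have value $>j$. In particular, $K_{r}$ is this sum over the set $\cH_{r}$ of admissible histories with $m_{h}\ge r$ that use only labels of degree less than $r$.
\end{lemma}
\begin{proof}
  We use induction on $j$. Step 3 first removes the histories of value $j$. For each remaining history $h$, the conjugation fixes $P_{h}$ if it commutes with $P_{j}$, and otherwise gives
  \begin{equation*}
    E_{j}^{\dagger}P_{h}E_{j}=\sum_{\nu\ge0}\frac{(2\ii\theta_{j}s^{m_{j}})^{\nu}}{\nu!}P_{j}^{\nu}P_{h}.
  \end{equation*}
  The $\nu$-th term appends $\nu$ copies of $j$ to $h$. If $j$ is of stage $k$, then $m_{h}\ge2^{k}$ and $m_{j}\ge2^{k}$. So every new history has a value of a later stage, and is admissible.
\end{proof}

\subsection{Size of the Angles}
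\begin{proposition}[Decay of the angles]
  \label{prop:angles}
  There is a constant $C_{0}\ge1$ such that $2|\theta_{j}|\le C_{0}^{m_{j}}$ for every label $j$.
\end{proposition}
\begin{proof}
  For a small constant $x_{0}>0$, let us define
  \begin{equation*}
    x_{k+1}\defeq x_{k}\bigl(2^{d+1}e^{b}\bigr)^{-2^{-k}},
    \qquad
    f_{k}\defeq\max_{e}\sum_{h\in\cH_{2^{k}}\text{ with root }e}|w_{h}|\,x_{k}^{m_{h}}.
  \end{equation*}
  We show by induction that $f_{k}\le2^{-(d+1)k}x_{0}$. This is clear for $k=0$.

  Set $\delta_{j}\defeq2e^{2b}|\theta_{j}|x_{k}^{m_{j}}$ for the labels $j$ of stage $k$. The histories that contribute to $\theta_{j}$ belong to $\cH_{2^{k}}$, and their roots lie within distance $\xi2^{k+1}$ of every site of $\supp P_{j}$. So, for every site $y$,
  \begin{equation}
    \label{eq:delta}
    \sum_{j\text{ of stage }k,\ y\in\supp P_{j}}\delta_{j}\le C2^{dk}f_{k}\le2^{-k},
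  \end{equation}
  provided that $x_{0}\le1/C$.

  Give each site the weight $\alpha_{y}=2^{-k}$ at the beginning of stage $k$, and lower $\alpha_{y}$ by $\delta_{j}$ on $\supp P_{j}$ when $j$ is processed. By \eqref{eq:delta} the weights stay nonnegative. With $x\defeq x_{k}e^{-b2^{-k}}$, consider the sum
  \begin{equation*}
    \Phi\defeq\sum_{h}|w_{h}|\,x^{m_{h}}\exp\Bigl(\sum_{y\in\supp P_{h}}\alpha_{y}\Bigr)
  \end{equation*}
  over the current histories with a fixed root. Initially $\Phi\le f_{k}$.

  Suppose that $P_{h}$ anticommutes with $P_{j}$. Their supports overlap, so lowering the weights gains a factor $e^{-\delta_{j}}$. Appending copies of $j$ adds only sites of $\supp P_{j}$, whose total weight is at most $2b$. Hence $h$ and its extensions together contribute at most $e^{-\delta_{j}}\sum_{\nu}\delta_{j}^{\nu}/\nu!=1$ times the previous contribution of $h$. Thus $\Phi$ does not increase.

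  At the end of the stage we therefore have $\sum_{h}|w_{h}|x^{m_{h}}\le f_{k}$. Since $m_{h}\ge2^{k}$, replacing $x$ by $x_{k+1}$ gives $f_{k+1}\le2^{-(d+1)}f_{k}$, which completes the induction. The $x_{k}$ decrease to a positive limit $1/C_{0}$, and \eqref{eq:delta} gives the claim.
\end{proof}

From now on we use a time step $\tau$ such that $1/\tau$ is an integer, and set $\eta\defeq C_{0}\tau$. The rotation $E_{j}(\tau)$ then has an angle of modulus at most $\eta^{m_{j}}$. We shall impose finitely many upper bounds on $\eta$, each depending only on $d$ and $\xi$. So $\tau$ is a constant.

\section{Extended Circuit with Slots}
\label{sec:extended}
In this section and the next, the lattice is a cube of side $N$, where $N$ exceeds a large constant, and the time is $\lfloor\log N\rfloor$. There are $S\defeq\lfloor\log N\rfloor/\tau$ steps. Let $r$ be the least power of two with $r\ge\log N$. By \eqref{eq:factorization} with $s=\tau$, the evolution is
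\begin{equation}
  \label{eq:steps}
  U=V^{(S)}R^{(S)}\cdots V^{(1)}R^{(1)},
\end{equation}
where $V^{(i)}$ and $R^{(i)}$ are the factors $V_{r}(\tau)$ and $R_{r}(\tau)$ of the $i$-th step.

A \textit{slot} at the site $x$ applies $X_{x}^{u}Z_{x}^{v}$, controlled by two qubits $u,v$ that no other gate uses. Let $\Sigma^{(i)}$ be a layer with one slot at each site. We define the \textit{extended circuit}
\begin{equation*}
  \cU\defeq V^{(S)}\Sigma^{(S)}\cdots V^{(1)}\Sigma^{(1)},
\end{equation*}
which acts on the lattice together with the controls of the slots. The goal of this section is the following:

\begin{proposition}[Depth of extended circuit]
  \label{prop:extended}
  A circuit of depth $O(\log N)$ and size $N^{O(1)}$ simulates $\cU$ with error zero.
\end{proposition}

\subsection{Rotations through Slots}
Let us first collect three tools. We say that a circuit $W$ \textit{realizes} an operator $V$ with amplitude $\lambda>0$ if
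\begin{equation*}
  \Pi W(\psi\otimes\ket{0})=\lambda V\psi\otimes g
  \quad\text{for all }\psi.
\end{equation*}
Here $g$ is a unit vector, and $\Pi$ projects one ancilla, the \textit{flag}, onto $\ket{1}$.

\begin{lemma}[Oblivious amplitude amplification~\cite{BCCKS}]
  \label{lem:amplification}
  Suppose that $W$ has depth $D$ and size $Q$, and realizes $V$ with amplitude at least $1/2$. If $U$ is unitary and $\norm{V-U}\le\delta\le1$, then a circuit of depth $O(D+\log Q)$ and size $O(Q)$ simulates $U$ to error $O(\sqrt{\delta})$.
\end{lemma}
\begin{proof}
  With one more rotated ancilla we may assume that the amplitude is exactly $1/2$. Let $J\psi\defeq\psi\otimes\ket{0}$ and $A\defeq\Pi WJ=\frac12V\otimes g$. Then
  \begin{equation*}
    \Pi\,W(2JJ^{\dagger}-1)W^{\dagger}(1-2\Pi)W\,J=3A-4AA^{\dagger}A=\tfrac12(3V-VV^{\dagger}V)\otimes g,
  \end{equation*}
  which is within $O(\delta)$ of $U\otimes g$. The output is a unit vector, so its unflagged part has norm $O(\sqrt{\delta})$. The reflections have depth $O(\log Q)$.
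\end{proof}

\begin{lemma}[Insertion]
  \label{lem:insertion}
  Let $\mathcal{V}$ be a circuit with layers of slots. Immediately after each such layer, insert a sequence of Pauli strings, each controlled by its own new qubit. Suppose that each string has diameter at most $M\ge2$, and that each site meets at most $M$ strings of each sequence. Then the new circuit equals $O_{2}\mathcal{V}O_{1}$, where $O_{1}$ and $O_{2}$ act only on the control qubits and on ancillas that they return to $\ket{0}$. They have depth $O(\log M)$, use $M^{O(1)}$ gates per slot, and join only qubits within distance $O(M)$.
\end{lemma}
\begin{proof}
  Write the strings as $\ii^{\phi_{j}}X^{u_{j}}Z^{v_{j}}$, with control bits $a_{j}$, and let $(u,v)$ be the controls of the layer. Their product with the layer is
  \begin{equation*}
    \ii^{\sum_{j}a_{j}\phi_{j}}\,(-1)^{\sum_{j<j'}a_{j}a_{j'}\,v_{j}\cdot u_{j'}+\sum_{j}a_{j}\,v_{j}\cdot u}\,
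    X^{u+\sum_{j}a_{j}u_{j}}Z^{v+\sum_{j}a_{j}v_{j}}.
  \end{equation*}
  Let $O_{1}$ apply this phase and add the two sums to $u$ and $v$, and let $O_{2}$ subtract them again. Each bit occurs in $M^{O(1)}$ terms, and each parity has at most $M$ terms. So trees of CNOT gates give the stated bounds.
\end{proof}

Next, consider a rotation $e^{-\ii\vartheta P}$ with $0\le\vartheta\le\pi/4$, the sign of the angle being absorbed into $P$. Let $\tan^{2}\beta=\tan\vartheta$. Prepare a qubit in the state $\cos\beta\ket{0}+\sin\beta\ket{1}$, let it control $P$, and then apply to it the gate
\begin{equation*}
  \begin{bmatrix}\cos\beta&-\ii\sin\beta\\ \sin\beta&\ii\cos\beta\end{bmatrix}.
\end{equation*}
We call the resulting qubit a \textit{coin}. Its values $0$ and $1$ are accompanied by the operators
\begin{equation}
  \label{eq:coin}
  \sqrt{1-p}\;e^{-\ii\vartheta P}
  \quad\text{and}\quad
  \sqrt{p}\;e^{\ii\pi P/4},
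  \qquad
  p=2\sin^{2}\beta\cos^{2}\beta\le4\vartheta,
\end{equation}
respectively. Notice that a failure, i.e., the value $1$, applies a known unitary, and that its probability does not depend on the state.

\subsection{Asynchronous Execution}
A \textit{guarded circuit} is a circuit with coins and bypasses. A coin, once produced, is only copied. A \textit{bypass} is a stretch of consecutive gates on one wire together with a \textit{guard}, which is a bit computed from earlier coins by classical reversible gates and not used afterwards. If the guard is $0$, the qubit skips the stretch. We require that the bypasses on a wire be nested or disjoint, and that coins and guards be produced outside all bypasses. We also require that, for every value $\omega$ of the coins, each gate be skipped by all of its qubits or by none.

We regard a guarded circuit as a directed graph. Its nodes are the gates and the entrance and the exit of each bypass. Its edges are the wire segments, an edge from each guard to its entrance, and an edge from each entrance directly to its exit. The \textit{duration} for $\omega$ is the largest number of nodes on a directed path whose nodes and edges are actually visited when the coins are $\omega$.

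\begin{lemma}[Asynchronous execution]
  \label{lem:asynchronous}
  Consider a guarded circuit with $Q$ nodes and qubits. Suppose that, with the coins projected onto $\omega$, it maps $\psi\otimes\ket{0}$ to $\sqrt{p(\omega)}\,V\psi\otimes z_{\omega}$, where $V$ is unitary and $z_{\omega}$ is a unit vector independent of $\psi$. Suppose also that the duration is at most $D$ with $p$-probability at least $1/2$. Then an ordinary circuit of depth $O(D+\log Q)$ and size $O(DQ)$ realizes $V$ with amplitude at least $2^{-1/2}$.
\end{lemma}
\begin{proof}
  Give each edge a register of two qubits, one for the content and one that records whether the edge is occupied. Initially the first edge of every wire is occupied.

  In one \textit{round}, each node computes into fresh ancillas whether it is ready, and if so it fires. A gate is ready when all its incoming edges are occupied; it acts on their contents and swaps these registers with its outgoing ones. An entrance is ready when its qubit and its guard have arrived; it reads the guard and passes the qubit to the appropriate outgoing edge. An exit passes on the qubit from whichever incoming edge is occupied. The graph has bounded degree, and so a round has constant depth.

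  Run $D$ rounds, set the flag if the last edge of every wire is occupied, and swap the contents back to their original places.

  Now expand each gate that produces a coin as the sum of its two outcomes. On the flagged branch each of these gates has fired exactly once, so this branch is a sum over $\omega$. For a fixed $\omega$ the guards have definite values. Hence the motion of the registers is a classical trajectory that depends only on $\omega$, and the contents undergo the visited gates in an order consistent with the circuit. By induction along paths, the trajectory is complete if the duration is at most $D$.

  The flagged branch is therefore $V\psi\otimes\sum_{\omega}\sqrt{p(\omega)}\,z'_{\omega}$, summed over the $\omega$ with a complete trajectory. The unit vectors $z'_{\omega}$ do not depend on $\psi$, and are orthogonal because they contain the coins.
\end{proof}

\subsection{Definition of the Method}
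Let $B\ge2$ be a power of two and $c$ a positive integer, both to be chosen. We say that a rotation has \textit{level} $k$ if $B^{k}\le m_{j}<B^{k+1}$, and set
\begin{equation*}
  \Delta_{k}\defeq2^{cB^{k+1}},
  \qquad\text{so that}\qquad
  \Delta_{k+1}=\Delta_{k}^{B}.
\end{equation*}
For an interval $I$ of steps, let $\cU_{k}(I)$ be the corresponding part of $\cU$ with the rotations of level above $k$ deleted. In each step of $\cU_{k}(I)$, the rotations of level $k$ come immediately after the slots.

Recall the coloring of the boxes and the count of the labels. If $c$ is large enough, independently of $B$, then a step of $\cU_{k}(I)$ consists of at most $\Delta_{k}$ layers of disjoint rotations or slots, each of diameter at most $\Delta_{k}$. The angles of level $k$ are at most
\begin{equation}
  \label{eq:gamma}
  \eta^{B^{k}}=\Delta_{k}^{-\gamma},
  \qquad
  \gamma\defeq\frac{\log(1/\eta)}{cB}.
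\end{equation}

Suppose that $|I|\le\Delta_{k}$. For a rotation $E_{j}$ of level $k$ in $\cU_{k}(I)$, let $F_{j}$ be the unitary that replaces it upon failure in \eqref{eq:coin}, and let $A_{j}$ be the product of all later layers of $\cU_{k}(I)$. We define the \textit{repair}
\begin{equation*}
  Y_{j}\defeq A_{j}E_{j}F_{j}^{-1}A_{j}^{-1}.
\end{equation*}
The gates outside the forward light cone of $E_{j}$ cancel here. So $Y_{j}$ is given by $\Delta_{k}^{O(1)}$ two-qubit gates without ancillas. They act on lattice qubits and slot controls within distance $\Delta_{k}^{3}$ of the anchor of $j$.

\begin{definition}[Guarded circuit $\cG_{k}(I)$]
  \label{def:method}
  Let $|I|\le\Delta_{k}$. The circuit $\cG_{0}(I)$ performs $\cU_{0}(I)$ gate by gate. For $k\ge1$, the circuit $\cG_{k}(I)$ is the following:
  \begin{enumerate}
  \item For each rotation of level $k$ in $I$, prepare a control qubit at its anchor. Apply the operation $O_{1}$ of \Cref{lem:insertion} for the Pauli strings of these rotations.
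  \item Divide $I$ into at most $\Delta_{k}/\Delta_{k-1}$ consecutive intervals $I'$ with $|I'|\le\Delta_{k-1}$, and run the circuits $\cG_{k-1}(I')$ in turn.
  \item Apply $O_{2}$, and turn the control qubits into coins. Compute the guards for Step 4 by trees of depth $O(\log\Delta_{k})$.
  \item Apply the repairs $Y_{j}$, from the last layer of $\cU_{k}(I)$ to the first. On each of its qubits, every gate of $Y_{j}$ lies in a bypass guarded by a copy of the coin of $j$. In addition, on each qubit the whole of this step lies in a bypass. Its guard is the OR of the coins from Step 3 within distance $\Delta_{k}^{3}$.
  \end{enumerate}
\end{definition}

A gate of $Y_{j}$ is visited by all its qubits if the coin of $j$ is $1$, and by none otherwise. So $\cG_{k}(I)$ is a guarded circuit. The repairs that belong to one layer commute. We order them by a coloring with $\Delta_{k}^{O(1)}$ colors, such that repairs of the same color act on disjoint sets of sites.

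Let us check by induction that $\cG_{k}(I)$ satisfies the first hypothesis of \Cref{lem:asynchronous} with $V=\cU_{k}(I)$, and that its coins are independent. By \Cref{lem:insertion} and \eqref{eq:coin}, Steps 1--3 apply $\cU_{k}(I)$ with $F_{j}$ in place of $E_{j}$ for the failed $j$, multiplied by the amplitudes of the coins. If no later layer contains a failure, then multiplication by $Y_{j}$ turns $F_{j}$ back into $E_{j}$. Hence Step 4 restores all the rotations.

\subsection{Duration of the Method}
Steps 1, 3 and 4 have depth $\Delta_{k}^{O(1)}$ even if nothing is skipped, and their gates have range $\Delta_{k}^{O(1)}$. Summing over the levels, we find an integer $a\ge3$ with the following property:
\begin{equation}
  \label{eq:worst}
  \parbox{.82\linewidth}{every directed path in $\cG_{k}(I)$ has at most $\Delta_{k}^{a}$ nodes, and stays within distance $\Delta_{k}^{a}$ of its starting site.}
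\end{equation}
We take $c$ so large that constant factors are absorbed into $\Delta_{k}\ge2^{c}\ge8$. Then $a$ depends only on $d$, and not on $B$. We now fix $B>a$, set
\begin{equation*}
  \sigma\defeq2B\bigl(1+d(a+1)\bigr),
\end{equation*}
and take $\eta$ so small that $\gamma\ge\sigma+3+d(a+1)$ in \eqref{eq:gamma}.

\begin{lemma}[Duration]
  \label{lem:duration}
  There is a constant $C$ such that, for every $k$, $I$ and site $x$, the following holds with probability at least $1-\Delta_{k}^{-\sigma}$: Every visited path in $\cG_{k}(I)$ that starts at $x$ has at most $C\Delta_{k}$ nodes.
\end{lemma}
\begin{proof}
  No triple $(0,I,x)$ is called bad. For $k\ge1$, we call $(k,I,x)$ \textit{bad} if one of the following occurs:
  \begin{itemize}
  \item some coin from Step 3 within distance $2\Delta_{k}^{a}$ of $x$ equals $1$;
  \item more than $2B$ of the intervals $I'$ have a site $x'$ within distance $\Delta_{k}^{a}$ of $x$ such that $(k-1,I',x')$ is bad.
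  \end{itemize}

  Suppose that $(k,I,x)$ is not bad, and consider a visited path that starts at $x$. By \eqref{eq:worst}, the outer guards of Step 4 are $0$ at all its sites. So it has $O(\log\Delta_{k})$ nodes in Steps 1, 3 and 4. It enters at most $2B$ of the circuits $\cG_{k-1}(I')$ at a bad site, and \eqref{eq:worst} bounds its length in those. Hence it has at most $t_{k}$ nodes, where $t_{0}=\Delta_{0}^{a}$ and
  \begin{equation*}
    t_{k}=\frac{\Delta_{k}}{\Delta_{k-1}}\,t_{k-1}+2B\Delta_{k-1}^{a}+O(\log\Delta_{k}).
  \end{equation*}
  Since $B>a$, this gives
  \begin{equation*}
    \frac{t_{k}}{\Delta_{k}}\le\frac{t_{k-1}}{\Delta_{k-1}}+\frac{2B}{\Delta_{k-1}}+O\left(\frac{\log\Delta_{k}}{\Delta_{k}}\right).
  \end{equation*}
  The increments are summable, and so $t_{k}\le C\Delta_{k}$.

  It remains to bound the largest probability $p_{k}$ that a triple of level $k$ is bad. Each site carries at most $\Delta_{k}^{2}$ coins from Step 3. The events for different $I'$ depend on disjoint sets of coins. Therefore, by \eqref{eq:coin} and \eqref{eq:gamma},
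  \begin{equation*}
    p_{k}\le4\Delta_{k}^{2+d(a+1)-\gamma}+\bigl(\Delta_{k}^{1+d(a+1)}p_{k-1}\bigr)^{2B+1}.
  \end{equation*}
  The first term is at most $\frac12\Delta_{k}^{-\sigma}$. If $p_{k-1}\le\Delta_{k-1}^{-\sigma}=\Delta_{k}^{-\sigma/B}$, then the second is at most $\Delta_{k}^{-\sigma(2B+1)/(2B)}\le\frac12\Delta_{k}^{-\sigma}$. Thus $p_{k}\le\Delta_{k}^{-\sigma}$ by induction.
\end{proof}

We can now prove the result announced at the beginning of this section.

\begin{proof}[Proof of \Cref{prop:extended}]
  We first cut $\cU$ into small pieces. Regard the product of the rotations of one box in one step as a single gate. Each stage then consists of $2^{d}$ layers. Summing the diameters of the gates over all layers, we see that the light cones of $\cU$ have radius at most an integer $\rho=O(Sr)=O(S^{2})$.

  Mark a gate if it crosses one of the hyperplanes $x_{1}\in4\rho\Z+\frac12$, or if it shares a qubit with an earlier marked gate. All unmarked gates can be moved in front of the marked ones. The unmarked gates lie between the hyperplanes, and the marked ones lie within distance $\rho$ of them. Repeating this in the other directions, we write $\cU$ as a product of $2^{d}$ factors. Each factor is a tensor product of subcircuits in disjoint boxes of side $O(\rho)\le S^{3}$.

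  It suffices to treat one such subcircuit. It has the same form as $\cU$, if we give the missing rotations the angle $0$ and the missing slots ancillary controls in the state $\ket{0}$.

  Choose $k$ with $\Delta_{k}\le S<\Delta_{k+1}$, and run $\cG_{k}$ on $\lceil S/\Delta_{k}\rceil$ consecutive intervals. This guarded circuit has $S^{O(1)}$ nodes. By \Cref{lem:duration}, its duration is $O(S)$ except with probability
  \begin{equation*}
    S^{3d+1}\Delta_{k}^{-\sigma}\le\Delta_{k}^{B(3d+1)-\sigma}\le\tfrac12.
  \end{equation*}
  So \Cref{lem:asynchronous} realizes the levels up to $k$, together with the slots, with amplitude at least $2^{-1/2}$ in depth $O(S)$.

  We perform all the remaining rotations at once through the slots, and we do not repair them. Instead, the flag also requires their coins to be $0$. Their degrees are less than $r\le2\log N$, so \Cref{lem:insertion} applies with $M=N^{O(1)}$ and adds the depth $O(\log N)$. Take $\eta$ so small that $C\eta\le2^{-cB(3d+2)}$, where $C^{m}$ bounds the number of labels of degree $m$ at a site. Then these angles add up to at most
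  \begin{equation*}
    S^{3d+1}\sum_{m\ge B^{k+1}}(C\eta)^{m}\le2S^{3d+1}\Delta_{k+1}^{-(3d+2)}\le\frac{2}{S}.
  \end{equation*}
  By \eqref{eq:coin}, all these coins are $0$ with probability at least $1/2$. The subcircuit is thus realized with amplitude at least $1/2$, and \Cref{lem:amplification} with $\delta=0$ simulates it exactly.
\end{proof}

\section{Parallel Treatment of the Remainder}
\label{sec:remainder}
\subsection{Encoding of the Dyson Series}
Let $R=R_{r}(\tau)$ be the remainder of one step. By \eqref{eq:factorization} and \Cref{lem:histories}, its Dyson series is
\begin{equation}
  \label{eq:Dyson}
  R=1+\sum_{z}(-\ii)^{q}\left(\prod_{l=1}^{q}\frac{w_{h_{l}}\tau^{m_{h_{l}}}}{m_{h_{1}}+\dots+m_{h_{l}}}\right)P_{h_{q}}\cdots P_{h_{1}},
\end{equation}
where $z=(h_{1},\dots,h_{q})$ runs over the nonempty sequences in $\cH_{r}$. Set $m_{z}\defeq\sum_{l}m_{h_{l}}$. The term of $z$ can be written as
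\begin{equation*}
  \eta^{m_{z}}f_{z}\,\ii^{\phi}X^{u}Z^{v},
\end{equation*}
where $f_{z}$ is a product of real factors of the forms
\begin{equation*}
  \frac{c_{e}}{C_{0}},
  \qquad
  \frac{2\theta_{j}}{C_{0}^{m_{j}}},
  \qquad
  \frac{1}{\nu_{i}},
  \qquad
  \frac{1}{m_{h_{1}}+\dots+m_{h_{l}}}.
\end{equation*}
By \Cref{prop:angles}, they all lie in $[-1,1]$.

We would like to prepare a superposition of these terms without growing the histories one label at a time. The following lemma allows us to start from uniformly random letters instead.

\begin{lemma}[Encoding]
  \label{lem:encoding}
  There are a constant $C_{1}$, independent of $\tau$, and a prefix-free encoding of the sequences $z$ by words over an alphabet of $8$ letters with the following properties:
  \begin{enumerate}
    \renewcommand{\theenumi}{\roman{enumi}}
  \item The word of $z$ has length $\mu_{z}\le C_{1}m_{z}$.
  \item A Boolean circuit with bounded fan-in, depth $O(\log N)$ and size $N^{O(1)}$ decides whether $3N$ given letters begin with such a word. If they do, it outputs $\mu_{z}$, $m_{z}$, $\phi$, $u$, $v$, and for each factor of $f_{z}$ a key of $O(\log N)$ bits that determines it.
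  \end{enumerate}
\end{lemma}
\begin{proof}
  Number the sites by interleaving the binary digits of their coordinates. Then every dyadic cube of side $2^{i}$ is an interval of $2^{di}$ consecutive numbers. At each site, number the labels anchored there in order of increasing degree. The serial number of $j$ has $O(m_{j})$ bits.

  Regard a history as the list of its labels, with repetitions, together with its root as a marked label of degree $1$. Sort this list by anchor, then by serial number, then by mark. For each entry, write in binary the gap between its anchor and the previous one (or $0$, for the first entry), its serial number, and its mark. Use three further letters to separate the fields, to separate the histories, and to end the word.

  (i)~The anchors of a history $h$ lie in the supports of a connected family of $m_{h}$ elementary strings. Following a walk through this family, we see that they meet $O(1+m_{h}/2^{i})$ dyadic cubes of side $2^{i}$. Consecutive anchors with a gap of at least $2^{di}$ lie in different such cubes, and so there are $O(1+m_{h}/2^{i})$ such gaps. Summing over $0\le i\le\log N+1$, we find that the gaps have $O(m_{h}+\log N)$ bits in total. The other fields have $O(m_{h})$ bits. Since $m_{h}\ge r\ge\log N$, the claim follows.

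  (ii)~Counting, iterated addition, comparison and sorting of $N^{O(1)}$ numbers have Boolean circuits of depth $O(\log N)$ and size $N^{O(1)}$; see, e.g., \citet{Vollmer}. So does any function of $O(\log N)$ bits with $N^{O(1)}$ output bits, by table lookup. We use a bounded number of rounds of these operations.

  Counting separators locates the fields. A valid field has $O(\log N)$ bits, because the labels have degree less than $r$. Sums of gaps give the anchors. We check that the word has exactly the prescribed form, with one root per history. Table lookup then gives the degree, the string and the rank of every label, and sorting by rank restores the histories.

  Sums and parities of prefixes give the values of all truncations, and counting gives the $\nu_{i}$. The first condition in \eqref{eq:admissible} is a parity. The second holds automatically if $m_{h'}\ge r$; otherwise we find the rank of $(m_{h'},P_{h'})$ by comparing it with all $N^{O(1)}$ labels of degree less than $r$. We also check that $m_{h}\ge r$. Finally, $u$ and $v$ are parities, and $\phi$ is a sum modulo $4$ over single entries and pairs of entries, as in the proof of \Cref{lem:insertion}.
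\end{proof}

\subsection{Evolution for Logarithmic Time}
\begin{proposition}[Logarithmic time in logarithmic depth]
  \label{prop:core}
  On a cube of side at most $N$, the evolution under \eqref{eq:H} for a time at most $\log N$ can be simulated to error $2^{-N}$ in depth $O(\log N)$ and size $N^{O(1)}$.
\end{proposition}
\begin{proof}
  By adding idle qubits and idle steps, we may assume that the evolution is \eqref{eq:steps}. Take $\eta\le\frac12\cdot16^{-C_{1}}$. Let $\tilde{R}^{(i)}$ be the series \eqref{eq:Dyson} for $R^{(i)}$, restricted to $\mu_{z}\le3N$. There are at most $8^{\mu}$ words of length $\mu$, and each has a term of norm at most $16^{-\mu}$. Hence
  \begin{equation}
    \label{eq:truncation}
    \bigl\|\tilde{R}^{(i)}-R^{(i)}\bigr\|\le2^{-3N}.
  \end{equation}

  We do the following for all steps $i$ in parallel. Prepare a qubit that equals $1$ with probability $1/N$, and $3N$ letters in the uniform superposition. This is a product state. If the first qubit is $0$, leave the controls of $\Sigma^{(i)}$ at zero. If it is $1$, decode the letters reversibly by \Cref{lem:encoding}, write $(u,v)$ into these controls, and apply the phase $\ii^{\phi}$.

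  In the second case we also multiply the amplitude by the factors of $f_{z}$ and by
  \begin{equation*}
    (N-1)\,8^{\mu_{z}}\eta^{m_{z}}\le\bigl(2\cdot8^{C_{1}}\eta\bigr)^{m_{z}}\le1,
  \end{equation*}
  or by $0$ if there is no valid word. Here we used $m_{z}\ge\log N$. For each factor $f$, this is done by rotating a fresh qubit to $f\ket{0}+\sqrt{1-f^{2}}\ket{1}$.

  Each $f$ is determined by a key of $O(\log N)$ bits. We compute one indicator bit for every possible key, copy the fresh qubit in the common eigenbasis of the rotations, apply all the controlled rotations in one layer, and undo the copying and the indicators (cf.\ \citet{MN}). Likewise, the Boolean circuit can be unfolded into formulas and evaluated reversibly on copies of its input. All of this has depth $O(\log N)$ and size $N^{O(1)}$.

  Now apply $\cU$ using \Cref{prop:extended}. Then erase the slot controls, undo the decoding and the preparation of the product state, and set the flag if all the qubits used in the last three paragraphs are $0$. The word of $z$ is selected with probability $8^{-\mu_{z}}/N$. So this circuit realizes
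  \begin{equation*}
    V^{(S)}\tilde{R}^{(S)}\cdots V^{(1)}\tilde{R}^{(1)}
  \end{equation*}
  with amplitude $(1-1/N)^{S}\ge1/2$. By \eqref{eq:truncation}, this operator is within $2S\,2^{-3N}$ of $U$. \Cref{lem:amplification} gives the error $O(\sqrt{S}\,2^{-3N/2})\le2^{-N}$.
\end{proof}

\section{Depth of the Simulation}
\label{sec:depth}
\subsection{Arbitrary Connectivity}
We now return to the lattice of side $L$.

\begin{theorem}[Depth with arbitrary connectivity]
  \label{thm:main}
  The evolution $U(T)$ under \eqref{eq:H} can be simulated to error $\eps$ by a circuit of depth $O(T+\log\log(n/\eps))$, with $n\polylog(nT/\eps)$ qubits and $nT\polylog(nT/\eps)$ gates.
\end{theorem}

Let us first state the block decomposition of \citet[Lemmas~5 and~6]{HHKL}. We include the proof because we need its dependence on the time.

\begin{lemma}[Block decomposition]
  \label{lem:blocks}
  For positive integers $t$ and $w$, the evolution $U(t)$ is within $Cnt(Ct/w)^{w}$ of a product of $3^{d}$ factors. Each factor is a tensor product over disjoint boxes of side at most $8\xi w$. In each box it is the evolution for time $t$, or its inverse, under a Hamiltonian obtained from $H$ by deleting terms.
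\end{lemma}
\begin{proof}
  Let $\alpha_{s}$ and $\beta_{s}$ be the Heisenberg evolutions of two Hamiltonians of the form \eqref{eq:H}, and set $\delta_{e}(s)\defeq\norm{\alpha_{s}(P_{e})-\beta_{s}(P_{e})}$. Suppose that they have the same terms overlapping $P_{e}$, with sum $H_{e}$. Then $f\defeq\alpha_{s}(P_{e})-\beta_{s}(P_{e})$ satisfies
  \begin{equation*}
    \dot{f}=\ii[\alpha_{s}(H_{e}),f]+\ii[\alpha_{s}(H_{e})-\beta_{s}(H_{e}),\beta_{s}(P_{e})].
  \end{equation*}
  The first term preserves the norm, so $\delta_{e}(s)\le2\sum_{e'}\int_{0}^{s}\delta_{e'}$, summed over the strings that overlap $P_{e}$. Iterating and using $\delta_{e'}\le2$, we obtain $\delta_{e}(s)\le2(Cs)^{w}/w!$ if the Hamiltonians agree within distance $\xi w$ of $\supp P_{e}$.

  Let $H_{1}$ consist of the terms of $H$ that cross one of the hyperplanes $x_{1}\in8\xi w\Z+\frac12$. Let $H_{2}$ consist of the terms contained within distance $3\xi w$ of these hyperplanes. The unitaries $U_{H-H_{1}}^{\dagger}U_{H}$ and $U_{H_{2}-H_{1}}^{\dagger}U_{H_{2}}$ are generated by $H_{1}$ in the interaction pictures of $H-H_{1}$ and of $H_{2}-H_{1}$, respectively. By the above estimate,
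  \begin{equation*}
    \bigl\|U_{H}-U_{H-H_{1}}U_{H_{2}-H_{1}}^{\dagger}U_{H_{2}}\bigr\|\le Cnt(Ct/w)^{w}.
  \end{equation*}
  Each of the three evolutions splits over disjoint slabs. We repeat this for each of them in the other directions.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
  Let $w\defeq\lceil C'\ell_{T}\rceil$ with a large constant $C'$, and $N\defeq8\xi w$. Divide $[0,T]$ into intervals of length $t\defeq\lfloor\log N\rfloor$, the last one possibly shorter. For large $C'$ we have $Ct/w\le1/2$ in \Cref{lem:blocks}. Apply that lemma in each interval, and \Cref{prop:core} in each box. Note that an inverse evolution is again an evolution of the form \eqref{eq:H}.

  The total error is $O(nT2^{-w})\le\eps$, and the number of gates is $nTN^{O(1)}$. The depth is
  \begin{equation*}
    O\bigl(\lceil T/t\rceil\log N\bigr)=O(T+\log\ell_{T})=O(T+\log\ell).
  \end{equation*}

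  In order to reuse the ancillas, we add a second copy of the lattice; cf.\ \citet{ANW}. If $W$ simulates a block unitary $U_{0}$ to error $\delta$, apply $W$, swap the two copies of the block, apply $W^{\dagger}$, and swap again. Up to the error $2\delta$, this applies $U_{0}\otimes U_{0}^{\dagger}$ and returns the other ancillas to $\ket{0}$. The state of the second copy does not depend on the input, and so it can be reused as it is.
\end{proof}

\subsection{Lattice Circuits}
\begin{theorem}[Depth of lattice circuits]
  \label{thm:lattice}
  The evolution $U(T)$ under \eqref{eq:H} can be simulated to error $\eps$ by a lattice circuit of depth $O(T+\ell/\log(2+\ell/T))$ with $\polylog(nT/\eps)$ qubits per site.
\end{theorem}
\begin{proof}
  Use intervals of length at most $t\defeq\min\{T,\lceil\ell_{T}\rceil\}$. With a large constant $C'$, set
  \begin{equation*}
    y\defeq\frac{\ell_{T}}{t},
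    \qquad
    w\defeq\left\lceil C'\left(t+\frac{\ell_{T}}{\log(2+y)}\right)\right\rceil.
  \end{equation*}
  Then $w/(Ct)\ge\sqrt{2+y}$, and so $(Ct/w)^{w}\le2^{-C'\ell_{T}/2}$. Hence \Cref{lem:blocks} causes a total error of at most $\eps/2$.

  For each box, move all its qubits to one of its sites by SWAP gates. This takes $O(w)$ layers if each qubit has its own ancilla at every site of the box. There, apply \Cref{thm:main} with the error $\eps/(4\cdot3^{d}nT)$, restore the ancillas as in its proof, and move the qubits back. This needs $\ell_{T}^{O(1)}$ qubits per site and the depth $O(w+t+\log\ell_{T})=O(w)$.

  The total depth is $O(\lceil T/t\rceil w)=O(T+\ell_{T}/\log(2+\ell_{T}/T))$. Since $\ell_{T}=\ell+\log T$, we may replace $\ell_{T}$ by $\ell$.
\end{proof}

\subsection{Lower Bounds}
The lower bounds come from light cones. The accumulation of many unlikely arrivals is used in a similar way by \citet{SWYZ}. We give a short argument that covers both models.

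\begin{theorem}[Lower bounds]
  \label{thm:lower}
  Suppose that the evolution $U(T)$ under every time-independent nearest-neighbor Hamiltonian \eqref{eq:H} can be simulated to error $\eps$ in depth $D$, with any number of ancillas. Then:
  \begin{enumerate}
    \renewcommand{\theenumi}{\roman{enumi}}
  \item If the circuits are lattice circuits, $D+1=\Omega\bigl(\min\{L,\ T+\ell/\log(2+\ell/T)\}\bigr)$.
  \item In any case, $D\ge\min\{\log L,\ \frac12\log\ell\}-O(1)$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  We use the chain of \citet{CDEL} on the sites $0,\dots,q$. For $0\le\varphi\le T/(q+1)$, let
  \begin{equation*}
    H=\frac{\varphi}{2T}\sum_{j=1}^{q}\sqrt{j(q+1-j)}\,(X_{j-1}X_{j}+Y_{j-1}Y_{j}).
  \end{equation*}
  It annihilates the all-zero state. On states with a single excitation, it generates a rotation of a spin $q/2$. An excitation that starts at $j$ is therefore found at $0$ at time $T$ with probability
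  \begin{equation*}
    p_{j}=\binom{q}{j}\sin^{2j}\varphi\,\cos^{2(q-j)}\varphi.
  \end{equation*}
  In particular, $p_{j}\ge(\varphi/2)^{2q}$ if $\varphi\le\pi/4$, and $p_{q}=1$ if $\varphi=\pi/2$.

  Take $q\defeq D+1$ for (i) and $q\defeq2^{D}$ for (ii). If $L<3q$, there is nothing to prove. Otherwise, pack at least $n/(6q)^{d}$ cubes of side $3q$ into the lattice, and in each place one chain along the first axis, starting at the lowest corner.

  Suppose that we can choose $M$ chains and one site in each, such that no chosen site lies in the backward light cone of the site $0$ of a chosen chain. Compare the all-zero input with the input excited at the chosen sites. The circuit gives the same distribution on these $M$ outputs in both cases. Under the exact evolution, one of them is excited with probability $0$ in the first case. In the second the probability is at least $1-(1-p)^{M}$, where $p$ is the smallest $p_{j}$ among the chosen sites. Hence
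  \begin{equation}
    \label{eq:arrival}
    1-(1-p)^{M}\le2\eps\le\tfrac12,
    \qquad\text{and so}\qquad
    Mp\le4\eps.
  \end{equation}

  (i)~We may choose all the chains and their sites $q$. If $q+1\le T/2$, then $\varphi=\pi/2$ contradicts \eqref{eq:arrival}. So $q=\Omega(T)$, and we may take $\varphi=T/(6q)\le\pi/4$. Now \eqref{eq:arrival} gives $n/\eps\le4(6q)^{d}(12q/T)^{2q}$, i.e., $\ell=O(q\log(2+q/T))$. This implies $q=\Omega(\ell/\log(2+\ell/T))$.

  (ii)~A backward light cone contains at most $2^{D}=q$ inputs. So each chain has a site outside the cone of its own site $0$. Draw an arrow from one chain to another if the cone of the first contains the site selected in the second. The out-degrees are at most $q$, and so there is an independent set containing a fraction $1/(2q+1)$ of the chains. With $\varphi=1/(q+1)$, \eqref{eq:arrival} gives $\ell=O(q\log(2q))=O(q^{2})$.
\end{proof}

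\end{document}
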